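# Rational dilation fails on every planar set with two holes in an interior component

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb C$ be compact, and suppose that some component of its interior is neither simply nor doubly connected. We construct a $4\times4$ matrix that has $K$ as a spectral set but has no normal boundary dilation. No symmetry, boundary regularity or finite connectivity is assumed. More generally, for every $n$ there is a matrix of size $2n+2$ whose functional calculus on $K$ is $n$-contractive but not $(n+1)$-contractive. For domains with non-hyperelliptic Schottky double we obtain a $3\times3$ counterexample, which is the smallest possible size.

## 1. Introduction

Let $K\subset\mathbb C$ be compact and let $T$ be a Hilbert space operator with spectrum in $K$. Call $T$ *$n$-contractive on $K$* if
$$\|F(T)\|\le \sup_K\|F\|$$
for all $n\times n$ rational matrix functions $F$ with poles off $K$. For $n=1$ this says that $K$ is a *spectral set* for $T$.

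By Arveson's theorem [Ar], $T$ is $n$-contractive for all $n$ exactly when it has a *normal boundary dilation*. This is a normal operator $N$ on a larger space, with spectrum in $\partial K$, such that $f(N)$ compresses to $f(T)$ for all rational $f$ with poles off $K$. *Rational dilation holds on $K$* if every operator having $K$ as a spectral set has such a dilation.

### Previous results

Rational dilation holds on the disc (Sz.-Nagy) and on simply connected domains (Berger, Foiaş, Lebow); see [Pa]. Agler [Ag] proved it for annuli. The negative results in the plane are as follows.

- Agler, Harland and Raphael [AHR] found a machine-generated matrix counterexample on one domain with two holes.
- Dritschel and McCullough [DM] proved failure on every domain with two holes and analytic boundary.
- Pickering [Pi] proved failure on finitely connected domains with analytic boundary and at least two holes, provided the Schottky double is hyperelliptic.

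Domains with $g\ge2$ holes have $3g-3$ moduli, and the hyperelliptic ones have $2g-1$. These theorems therefore miss the generic domain with three or more holes. Dritschel, Jury and McCullough [DJM, §1.1] predicted that hyperellipticity is unnecessary. I know of no later resolution.

### New results

**Theorem A.** *Let $K\subset\mathbb C$ be compact. Suppose that a component $U$ of its interior is neither simply nor doubly connected. For every $n\ge1$ there is a matrix of size $2n+2$, with a single eigenvalue $a\in U$, that is $n$-contractive but not $(n+1)$-contractive on $K$. In particular, rational dilation fails on $K$ for a $4\times4$ matrix.*

Together with the positive results, this settles the problem for domains bounded by finitely many disjoint Jordan curves: **rational dilation holds if and only if there is at most one hole.** Theorem A also covers infinite connectivity, and it shows that no fixed matrix size suffices to test for a dilation.

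**Theorem B.** *Let $\Omega$ be a bounded domain bounded by finitely many disjoint analytic Jordan curves. Suppose its Schottky double carries no nonconstant meromorphic function of degree at most two. Then some $3\times3$ matrix is $1$-contractive but not $2$-contractive on $\overline\Omega$.*

The size in Theorem B is optimal, because contractive $2\times2$ matrices always dilate (see [Mi], [BM]).

Two questions are not settled here. One concerns irregular sets, such as Swiss cheeses, that have no interior component as in Theorem A. The other is whether size three suffices in the hyperelliptic case.

### Method

The proofs in [DM] and [Pi] use theta functions. In a different setting, Kuijlaars and Mo [KM] replaced theta functions by meromorphic differentials having one distinguished point on each of $g$ real ovals of a curve of genus $g$. A count of zeros then replaces the study of the theta divisor, and one works with the Abelian integral directly.

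A similar configuration arises for the square of the Garabedian kernel on the Schottky double. Its zeros lie one on each of $g$ ovals, which forces the sublevel and superlevel sets of the imaginary part of its Abelian integral to be connected. This gives an estimate independent of the domain (Lemma 1).

With that estimate we describe matrix functions near the Ahlfors function to second order. Two holes provide two independent real directions of deformation. Assigning noncommuting matrices to these directions produces the counterexamples.

## 2. A universal estimate for the Garabedian kernel

A *regular domain* is a bounded domain $\Omega$ whose boundary $\Gamma$ consists of $g+1$ disjoint analytic Jordan curves. Its Schottky double has genus $g$, and these curves are the real ovals. Let $\mathbf t$ be the positively oriented unit tangent to $\Gamma$.

Let $S$ and $L$ be the Szegő and Garabedian kernels, and put $\Lambda=2\pi L$. We use the following classical facts [Be1], [Be2, §3].

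**(K1)** The function $\Lambda(z,w)-1/(z-w)$ is antisymmetric and holomorphic near $\overline\Omega\times\overline\Omega$. In particular, $\Lambda(z,w)^2=(z-w)^{-2}+O(1)$.

**(K2)** Away from the boundary diagonal, $S(z,w)=\overline{S(w,z)}$ extends across the boundary, holomorphically in $z$ and antiholomorphically in $w$. Moreover,
$$\overline{S(z,w)}=-iL(z,w)\mathbf t(z)\qquad(z\in\Gamma,\ w\in\overline\Omega\setminus\{z\}).$$

**(K3)** For $a\in\Omega$, the function $L(\cdot,a)$ has no zeros in $\overline\Omega$. The *Ahlfors function* $\varphi=S(\cdot,a)/L(\cdot,a)$ maps $\Omega$ properly onto the unit disc with degree $g+1$. It satisfies $\varphi(a)=0$ and $\varphi'(a)=2\pi S(a,a)>0$.

**Lemma 1.** *There is an absolute constant $C_0$ such that, for every regular domain,*
$$\left|\frac{\partial_w\Lambda(\zeta,w)}{\Lambda(\zeta,w)}\right|\le\frac{C_0}{\operatorname{dist}(w,\Gamma)}\qquad(\zeta\in\Gamma,\ w\in\Omega).$$

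*Proof.* Label the boundary curves $\Gamma_0,\dots,\Gamma_g$ so that $\zeta\in\Gamma_0$. Put $\omega(z)=\mathbf t(\zeta)\Lambda(z,\zeta)^2$. By antisymmetry, it suffices to bound $\operatorname{dist}(z,\Gamma)\,|\omega'(z)/\omega(z)|$.

*Step 1: the zeros.* Using (K2) in both variables gives
$$\omega(z)\mathbf t(z)=4\pi^2|S(z,\zeta)|^2\ge0\qquad(z\in\Gamma\setminus\{\zeta\}).\tag{1}$$
So $\omega\,dz$ extends by reflection to a meromorphic differential on the double. Its only pole is the double pole at $\zeta$, so it has $2g$ zeros, all of even order.

If $\omega$ had no zero on some $\Gamma_j$ with $j\ge1$, its winding number along $\Gamma_j$ would be even. This contradicts (1), because $\mathbf t$ has winding number $\pm1$. Hence $\omega$ has one double zero on each of $\Gamma_1,\dots,\Gamma_g$ and no other zeros. (This description of the zeros is known; see [Be2, §3].)

*Step 2: the Abelian integral.* The periods of $\omega\,dz$ over $\Gamma_1,\dots,\Gamma_g$ are real, and these curves generate the homology of $\overline\Omega$. Therefore
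$$u=\operatorname{Im}\int\omega\,dz$$
is single valued on $Y=\overline\Omega\setminus\{\zeta\}$. It is constant on each boundary curve. Normalize it to vanish on $\Gamma_0\setminus\{\zeta\}$.

By (1), the inward normal derivative of $u$ is positive except at finitely many points. So $u$ has no local maximum on $Y$.

At the double zero on $\Gamma_j$, we have $u=\text{const}+\operatorname{Im}x^3$ in a local coordinate $x$ in which $\Omega$ is the upper half-plane. So $u$ takes values below $u|_{\Gamma_j}$ arbitrarily near that zero.

Near $\zeta$ we have $u=\operatorname{Im}W$, where $W$ has a simple pole. For large $M$, the function $W$ maps a punctured relative neighbourhood $V\subset Y$ of $\zeta$ homeomorphically onto $\{\operatorname{Im}W\ge0,\ |W|>M\}$.

We claim that *for each real $t$, the subsets $\{u>t\}$ and $\{u<t\}$ of $Y$ are path connected or empty.*

A component of $\{u>t\}$ that misses $V$ would contain a local maximum of $u$. So every component meets $V\cap\{u>t\}$, which is connected. There is thus only one component.

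Now let $Z$ be a component of $\{u<t\}$. If $Z$ meets $V$, the description of $V$ shows that $Z$ meets $\Gamma_0$. Otherwise $u$ attains its infimum over $Z$ at a point of $Z$, which must lie on some $\Gamma_j$. If $j\ge1$, then $Z$ contains a relative neighbourhood of $\Gamma_j$, and hence smaller values of $u$. So $j=0$. Every component therefore contains the connected set $\Gamma_0\setminus\{\zeta\}$, and the claim follows.

*Step 3: rescaling.* We use the rescaling method of Lohwater–Pommerenke and Zalcman [Z]. Suppose the lemma is false. Then there are domains $\Omega_m$, functions $\omega_m$ as above, and closed discs $\overline D(a_m,r_m)\subset\Omega_m$ with $r_m|P_m(a_m)|\to\infty$, where $P_m=\omega_m'/\omega_m$. By Step 1, $P_m$ is holomorphic in $\Omega_m$.

Let $z_m$ maximize $(r_m-|z-a_m|)|P_m(z)|$ on the disc. The maximum $M_m$ tends to infinity. With $s_m=1/P_m(z_m)$,
$$|s_mP_m(z_m+s_mx)|\le \frac{M_m}{M_m-|x|}\qquad(|x|<M_m).$$
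These functions equal $1$ at $x=0$. By the theorems of Montel and Liouville, they converge locally uniformly to $1$. Hence
$$\omega_m(z_m+s_mx)/\omega_m(z_m)\to e^x.$$

Pass to a subsequence and translate $x$ by a suitable imaginary constant. After multiplying $u_m(z_m+s_mx)$ by a positive constant and adding a real constant, we obtain functions
$$v_m(x)\to\operatorname{Re}e^x$$
locally uniformly. Their sublevel and superlevel sets are path connected.

Consider the polygonal paths
$$\sigma_+:\ 1\to-2\to-2+2\pi i\to1+2\pi i,$$
$$\sigma_-:\ 1+\pi i\to-3+\pi i\to-3+3\pi i\to1+3\pi i.$$
They cross exactly once, transversally. For large $m$:

- $v_m>-1$ on $\sigma_+$, and $v_m>1$ at its endpoints;
- $v_m<1$ on $\sigma_-$, and $v_m<-1$ at its endpoints.

Close $\sigma_+$ by a path in $\{v_m>1\}$, and close $\sigma_-$ by a path in $\{v_m<-1\}$. This creates no new intersections between the two curves. We obtain two closed plane curves with odd intersection number, which is impossible. ∎

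## 3. Moment formulas

In Sections 3–5, $\Omega$ is a regular domain with
$$D(a,r)\subset\Omega\subset D(a,1/r).\tag{2}$$
In this section, constants depend only on $r$ and on the index $j$ where it appears.

Let $\varphi$ be the Ahlfors function at $a$, and put $c=\varphi'(a)$. We expand scalar or matrix functions near $a$ as
$$f=\sum_{j\ge0}f_j\varphi^j.$$
Define
$$d\rho=\frac{|S(z,a)|^2}{S(a,a)}\,|dz|\ \text{ on }\Gamma,\qquad
\lambda(z)=\frac1c\left(\frac{\partial_w\Lambda(z,a)}{\Lambda(z,a)}-\frac{\varphi''(a)}{2c}\right).$$
The measure $\rho$ was used by Misra [Mi] to dilate $2\times2$ matrices. The function $\lambda$ is holomorphic on $\overline\Omega$ except for a simple pole at $a$ with residue $1/c$. On $\Gamma$ put
$$h=\lambda-\bar\varphi.$$

**Lemma 2.**

(a) *For bounded holomorphic $f$ on $\Omega$, identified with its boundary values,*
$$f_0=\int f\,d\rho,\qquad f_1=\int f\bar\varphi\,d\rho,\qquad f_2=\int f\bar\varphi\lambda\,d\rho.$$

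(b) *We have $r\le c\le1/r$, $\ |\lambda|\le C$ on $\Gamma$, and $|f_j|\le C_j\|f\|_{L^2(\rho)}$.*

(c) *The function $h$ is orthogonal to $1,\varphi,\bar\varphi$ in $L^2(\rho)$. Both $\varphi h$ and $\varphi\bar h$ extend holomorphically to $\overline\Omega$, and the extensions vanish at $a$.*

*Proof.* (a) By (K2), $\bar\varphi\,d\rho=\Lambda(z,a)^2dz/(2\pi ic)$. By (K1),
$$\frac1{2\pi i}\int_\Gamma f(z)\Lambda(z,w)^2\,dz=f'(w).$$
Taking $w=a$ gives the formula for $f_1$. Applying that formula to $f\varphi$ gives the one for $f_0$. Differentiating in $w$ and using $f''(a)=f_1\varphi''(a)+2c^2f_2$ gives the one for $f_2$. In particular, $\rho$ is a probability measure.

(b) The Schwarz lemma gives $c\le1/r$. Part (a) applied to $r(z-a)$ gives $c\ge r$. The bound for $\lambda$ now follows from Lemma 1 and Cauchy's estimate for $\varphi''(a)$.

Put $\gamma(z)=(z-a)^2\Lambda(z,a)^2$. This function is holomorphic, $\gamma(a)=1$, and $|\gamma\,dz|=2\pi c|z-a|^2d\rho$ on $\Gamma$. Cauchy's formula gives
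$$|f\gamma|\le C\|f\|_{L^2(\rho)}\quad\text{on }D(a,r/2).$$
The case $f=1$ shows that $|\gamma|\ge1/2$ on a disc about $a$ whose radius depends only on $r$. On that disc $|f|\le C\|f\|_{L^2(\rho)}$. Each Taylor coefficient of the local inverse $\varphi^{-1}$ is bounded in terms of $r$, so the bounds for $f_j$ follow.

(c) Part (a) gives
$$\int\varphi\,d\rho=\int\varphi^2d\rho=\int\lambda\,d\rho=\int\bar\varphi\lambda\,d\rho=0,\qquad\int\varphi\lambda\,d\rho=1.$$
These identities imply the orthogonality.

Next, $\varphi h=\varphi\lambda-1$ is holomorphic. Differentiating (K2) in $w$ gives, on $\Gamma$,
$$\varphi\cdot\overline{\partial_w\Lambda(\cdot,a)/\Lambda(\cdot,a)}=\partial_{\bar w}S(\cdot,a)/L(\cdot,a).$$
The right side is holomorphic on $\overline\Omega$, so $\varphi\bar h=\varphi\bar\lambda-\varphi^2$ extends holomorphically too. Both extensions have integral zero, so they vanish at $a$. ∎

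For $\theta\in\mathbb C$, define the meromorphic function $q_\theta=\theta\lambda-\bar\theta\varphi$. It satisfies
$$\operatorname{Re}q_\theta=\operatorname{Re}(\theta h)\quad\text{on }\Gamma.\tag{3}$$
The construction depends on the positivity of
$$\Delta(\Omega,a)=\min_{|\theta|=1}\int(\operatorname{Re}\theta h)^2\,d\rho.$$

## 4. Matrix functions near the Ahlfors function

Let $\mathcal S_n$ be the set of holomorphic $F:\Omega\to M_n$ with $\|F\|\le1$ and $F(a)=0$. For a matrix $Z$, write $\operatorname{Re}Z=(Z+Z^*)/2$.

**Lemma 3.** *Let $F\in\mathcal S_n$ with $F_1\ge0$, and put $D=I-F_1$. On $\Gamma$ write $\bar\varphi F=I-P+iH$ with $P,H$ Hermitian. Then*
$$P\ge0,\qquad\int P\,d\rho=D,\qquad\int H^2d\rho\le2D,\tag{4}$$
$$F_2=i\int Hh\,d\rho-\int P(h+2\bar\varphi)\,d\rho,\tag{5}$$
$$F_j^*F_j+F_jF_j^*\le C_jD\qquad(j\ge2).\tag{6}$$

*Proof.* The function $M=\bar\varphi F$ takes contractive values and has integral $F_1$. This gives the first two statements in (4). Also
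$$(I-P)^2+H^2=\tfrac12(M^*M+MM^*)\le I,$$
so $H^2\le2P$.

Since $\int M^*\bar\varphi\,d\rho=F(a)^*=0$, we have
$$\int M\bar\varphi\,d\rho=\int(M+M^*)\bar\varphi\,d\rho=-2\int P\bar\varphi\,d\rho.$$
Substituting this in $F_2=\int M(h+\bar\varphi)\,d\rho$ gives (5).

Finally, $\int(F-\varphi I)^*(F-\varphi I)\,d\rho\le2D$, and likewise with the factors reversed. Apply Lemma 2(b) to the entries of $(F-\varphi I)\xi$ and $\xi^*(F-\varphi I)$, for $\xi\in\mathbb C^n$, to get (6). ∎

For the rest of Sections 4 and 5, assume $\Delta(\Omega,a)\ge\Delta_0>0$. Constants may now also depend on $\Delta_0$ and on matrix sizes, but not otherwise on $\Omega$.

Choose an orthonormal basis $e_1,e_2$ of the real span of $\operatorname{Re}h,\operatorname{Im}h$ in $L^2(\rho)$. Write
$$e_j=\operatorname{Re}(\theta_jh),\qquad ih=\alpha_1e_1+\alpha_2e_2.$$
Then $|\theta_j|\le\Delta_0^{-1/2}$ and $|\alpha_j|\le C$. Moreover,
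$$(\operatorname{Re}\theta\alpha_1)^2+(\operatorname{Re}\theta\alpha_2)^2\ge\Delta_0\qquad(|\theta|=1).$$
Thus $(\alpha_1,\alpha_2)$ lies in a fixed compact set of $\mathbb R$-linearly independent pairs of complex numbers.

**Lemma 4.** *Let $E_1,E_2\in M_k$ be Hermitian. For $0<\varepsilon\le1$ there is $F\in\mathcal S_k$, holomorphic on $\overline\Omega$, with*
$$F_1=I+O(\varepsilon^2),\qquad \operatorname{Re}F_1=I-\tfrac{\varepsilon^2}2(E_1^2+E_2^2)+O(\varepsilon^3),$$
$$F_2=\varepsilon(\alpha_1E_1+\alpha_2E_2)+O(\varepsilon^2),\qquad F_j=O(\varepsilon)\quad(j\ge3).$$
*The constants may also depend on $j$ and on a bound for $\|E_1\|,\|E_2\|$.*

*Proof.* By Lemma 2(c), $p_j=\varphi e_j$ extends holomorphically and vanishes at $a$. Therefore
$$w_{jl}=\tfrac12(p_jq_{\theta_l}+p_lq_{\theta_j})$$
is holomorphic on $\overline\Omega$. By (3), $\operatorname{Re}(\bar\varphi w_{jl})=e_je_l$ on $\Gamma$.

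Replace $w_{jl}$ by $w_{jl}-w_{jl}(a)+\overline{w_{jl}(a)}\,\varphi^2$. This preserves the last identity and makes $w_{jl}(a)=0$. All these functions are uniformly bounded, by Lemma 2(b) and the maximum principle.

Put $H=e_1E_1+e_2E_2$ and $W=\sum_{j,l}w_{jl}E_jE_l$. Since $w_{jl}=w_{lj}$, we have $\operatorname{Re}(\bar\varphi W)=H^2$ on $\Gamma$. Define
$$\widetilde F=\varphi I+i\varepsilon(p_1E_1+p_2E_2)-\tfrac{\varepsilon^2}2W.$$
On $\Gamma$,
$$\bar\varphi\widetilde F=I+i\varepsilon H-\tfrac{\varepsilon^2}2\bar\varphi W,\qquad\text{so}\qquad \widetilde F^*\widetilde F=I+O(\varepsilon^3).$$
Hence $F=\widetilde F/(1+C\varepsilon^3)$ lies in $\mathcal S_k$ for a suitable $C$.

The formulas for $F_1$ and $F_2$ follow from Lemma 2(a), using $\int e_j\,d\rho=0$ and $i\int e_j\lambda\,d\rho=\alpha_j$. The bound for $F_j$ follows from $F-\varphi I=O(\varepsilon)$. ∎

## 5. The matrix

Fix $n\ge1$ and put $k=n+1$. Let $J\in M_k$ be the nilpotent Jordan block, and set
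$$B_j=\operatorname{Re}(\alpha_jJ)\qquad(j=1,2).$$
The complex span of $B_1,B_2$ contains $J$ and $J^*$. So only scalars commute with both $B_j$, and the same holds for their transposes $B_j^{\mathsf T}$.

**Lemma 5.** *There is $\kappa\in(0,1)$, depending only on $n,r,\Delta_0$, such that*
$$\sum_{j=1}^2\|(Y_j\otimes I-I\otimes B_j)x\|^2\ge2\kappa$$
*for all Hermitian $Y_1,Y_2\in M_n$ and all unit vectors $x\in\mathbb C^n\otimes\mathbb C^k$.*

*Proof.* Regard $x$ as an $n\times k$ matrix of Hilbert–Schmidt norm one. The vectors in the sum become $z_j=Y_jx-xB_j^{\mathsf T}$. We have
$$x^*z_j-z_j^*x=[B_j^{\mathsf T},x^*x],$$
so the sum is at least $\frac14\sum_j\|[B_j^{\mathsf T},x^*x]\|_{HS}^2$.

The matrix $x^*x$ has trace one and rank less than $k$, so it is not scalar. The last expression is therefore positive. It does not involve the $Y_j$, and it is continuous on the compact set of triples $(x,\alpha_1,\alpha_2)$. ∎

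For small $\varepsilon>0$, define
$$Q=B_1^2+B_2^2-\kappa I,\qquad R=I-\tfrac{\varepsilon^2}2Q,$$
$$N=\begin{pmatrix}\varepsilon J&(R^2-\varepsilon^2JJ^*)^{1/2}\\0&0\end{pmatrix},\qquad T=\varphi^{-1}(N).\tag{7}$$
Here $N$ is nilpotent, and $\varphi^{-1}$ is the local inverse taking $0$ to $a$. Thus $T$ has size $2n+2$, its only eigenvalue is $a$, and $\|T\|\le C$.

**Proposition 6.** *There is $\varepsilon>0$, depending only on $n,r,\Delta_0$, such that:*

1. *$\|F(T)\|\le\sup_\Omega\|F\|$ for every bounded holomorphic $F:\Omega\to M_n$;*
2. *$\|F(T)\|\ge1+\kappa\varepsilon^2/4$ for some $F\in\mathcal S_{n+1}$.*

*Proof.* If $F(a)=0$, then $F(T)=\sum_{j\ge1}F_j\otimes N^j$. Put
$$G=\sum_{j=1}^kF_j\otimes(\varepsilon J)^{j-1}.$$
The only nonzero block of $F(T)F(T)^*$ is $G(I\otimes R^2)G^*$. Hence
$$\|F(T)\|=\|G(I\otimes R)\|.\tag{8}$$

*Proof of 2.* Take $F$ from Lemma 4 with $E_j=B_j^{\mathsf T}$. Let $x\in\mathbb C^k\otimes\mathbb C^k$ correspond to the matrix $k^{-1/2}I$. Then $(E_j\otimes I)x=(I\otimes B_j)x$. With $b=\sum_j\|(I\otimes B_j)x\|^2$,
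$$\operatorname{Re}\langle G(I\otimes R)x,x\rangle
=1-\tfrac{\varepsilon^2}2b+\varepsilon^2b-\tfrac{\varepsilon^2}2(b-\kappa)+O(\varepsilon^3)
=1+\tfrac\kappa2\varepsilon^2+O(\varepsilon^3).$$
This proves 2 for all sufficiently small $\varepsilon$.

*Proof of 1.* We first reduce to $F\in\mathcal S_n$. For a strict contraction $Z$, the Möbius map
$$m_Z(W)=(I-ZZ^*)^{-1/2}(W-Z)(I-Z^*W)^{-1}(I-Z^*Z)^{1/2}$$
preserves the closed unit ball and has inverse $m_{-Z}$. If $\sup\|F\|<1$, then $\Psi=m_{F(a)}\circ F$ lies in $\mathcal S_n$, and $F(T)=m_{-F(a)\otimes I}(\Psi(T))$. So it suffices to treat $\mathcal S_n$. Multiplying by a constant unitary, we may also assume $F_1\ge0$.

Use the notation of Lemma 3, and write $D$ for $D\otimes I$, and similarly for other matrices acting on the first factor. Suppose that there are unit vectors $\xi,\eta$ with
$$v:=\operatorname{Re}\langle G(I\otimes R)\xi,\eta\rangle>1.$$
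Put $d=1-\operatorname{Re}\langle F_1\xi,\eta\rangle$. Then
$$2d=\langle D\xi,\xi\rangle+\langle D\eta,\eta\rangle+\|F_1^{1/2}(\xi-\eta)\|^2.$$
Since $F_1+D=I$, it follows that $\|\xi-\eta\|^2\le4d$. By (6), both $\|F_j\xi\|$ and $\|F_j^*\eta\|$ are $O(\sqrt d)$ for $2\le j\le k$. Consequently
$$1<v\le1-d+C(\varepsilon\sqrt d+\varepsilon^2),$$
which forces $d=O(\varepsilon^2)$.

Choose $x\in\{\xi,\eta\}$ with $\langle Dx,x\rangle\le d$. The vectors $\xi-x$, $\eta-x$, $Dx$, $F_2x$ and $F_2^*x$ are all $O(\varepsilon)$. The terms of $G$ with $j\ge3$ contribute $O(\varepsilon^3)$ to $v$. Therefore
$$v=1-d+\varepsilon\operatorname{Re}\langle(F_2\otimes J)x,x\rangle-\tfrac{\varepsilon^2}2\langle(I\otimes Q)x,x\rangle+O(\varepsilon^3).\tag{9}$$

Define Hermitian matrices $Y_j=\int He_j\,d\rho$. Bessel's inequality and (4) give $Y_1^2+Y_2^2\le2D$. Hence
$$d\ge\tfrac12\sum_j\|(Y_j\otimes I)x\|^2.\tag{10}$$

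The first term of (5) equals $\alpha_1Y_1+\alpha_2Y_2$. For the second, $P\ge0$ gives
$$|\langle(P\otimes J)x,x\rangle|\le\langle(P\otimes I)x,x\rangle.$$
The right side has integral at most $d$, and $h$ is uniformly bounded. Thus
$$\operatorname{Re}\langle(F_2\otimes J)x,x\rangle=\sum_j\langle(Y_j\otimes B_j)x,x\rangle+O(\varepsilon^2).\tag{11}$$

Insert (10) and (11) into (9) and complete the squares. Lemma 5, applied to $Y_j/\varepsilon$, gives
$$v\le1-\tfrac12\sum_j\|(Y_j\otimes I-\varepsilon I\otimes B_j)x\|^2+\tfrac\kappa2\varepsilon^2+O(\varepsilon^3)
\le1-\tfrac\kappa2\varepsilon^2+O(\varepsilon^3).$$
The constants are independent of $F,\xi,\eta$. For sufficiently small $\varepsilon$ this contradicts $v>1$. ∎

## 6. Proof of Theorem A

Let $K$ and $U$ be as in Theorem A. Choose regular domains $\Omega_m$ with
$$U\subset\Omega_m\subset\{z:\operatorname{dist}(z,K)<1/m\},\qquad\partial\Omega_m\cap K=\varnothing.$$
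For example, approximate $\operatorname{dist}(\cdot,K)$ closely by a real polynomial on a large disc. Take the sublevel set for a regular value near $1/(2m)$, and let $\Omega_m$ be its component containing $U$.

For each $a\in U$, condition (2) holds for all $\Omega_m$ with a single $r$.

**Lemma 7.** *If $\liminf_m\Delta(\Omega_m,a)=0$, then $a$ is fixed by an anticonformal automorphism of $U$.*

*Proof.* Pass to a subsequence along which $\Delta(\Omega_m,a)\to0$. On $\Omega_m$ put $\chi_m=iq_\theta$, where $\theta$ attains the minimum defining $\Delta$. By (3) and Lemma 2,
$$\sup_{\partial\Omega_m}|\chi_m|\le C,\qquad\int(\operatorname{Im}\chi_m)^2\,d\rho_m\to0.$$
The only pole of $\chi_m$ is a simple pole at $a$, with residue of modulus in $[r,1/r]$. After subtraction of their principal parts, the $\chi_m$ are uniformly bounded on $\Omega_m$.

Passing to a further subsequence, we may assume the following.

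- The $\chi_m$ converge on $U$ to a meromorphic function $\chi$ whose only pole is a simple pole at $a$.
- The images of $\rho_m$ under $z\mapsto(z,\chi_m(z))$ converge weakly to a probability measure $\nu$.

The measure $\nu$ has compact support in $(K\setminus U)\times\mathbb R$. Denote the coordinates by $(z,x)$. For $\zeta\in\mathbb C\setminus\mathbb R$ define
$$M(\zeta)=\int\frac{d\nu}{x-\zeta},\qquad Z(\zeta)=\frac1{M(\zeta)}\int\frac{z\,d\nu}{x-\zeta}.$$
These functions are holomorphic, since $\operatorname{Im}M(\zeta)\ne0$. We show that $Z$ inverts $\chi$.

For $|\zeta|$ larger than a constant independent of $m$, the argument principle shows that $\chi_m-\zeta$ has exactly one zero $Z_m(\zeta)$ in $\Omega_m$. It satisfies $|Z_m(\zeta)-a|\le C/|\zeta|$. If $f$ is holomorphic on $\overline\Omega_m$, then
$$\frac{f-f(Z_m(\zeta))}{\chi_m-\zeta}$$
is holomorphic there and vanishes at $a$. By Lemma 2(a),
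$$\int\frac{f\,d\rho_m}{\chi_m-\zeta}=f(Z_m(\zeta))\int\frac{d\rho_m}{\chi_m-\zeta}.\tag{12}$$
We apply (12) to three choices of $f$.

*First, take $f(z)=z$.* For large nonreal $\zeta$ we get $Z_m(\zeta)\to Z(\zeta)$. Hence $Z(\zeta)\in U$ and $\chi(Z(\zeta))=\zeta$ for these $\zeta$.

*Second, take $f(z)=1/(z-b)$ with $b\notin K$.* In the limit,
$$(Z(\zeta)-b)\int\frac{d\nu}{(z-b)(x-\zeta)}=M(\zeta).$$
By analytic continuation this holds on both half-planes. Since $M\ne0$, the function $Z$ omits $b$.

So $Z$ maps each half-plane onto a connected open subset of $K$ that meets $U$, and hence into $U$. By analytic continuation, $\chi\circ Z$ is the identity on $\mathbb C\setminus\mathbb R$. In particular,
$$\chi(U)\supset\mathbb C\setminus\mathbb R.\tag{13}$$

*Third, take $f(z)=(\chi_m(z)-\chi_m(w))(z-a)/(z-w)$ with $w\in U\setminus\{a\}$.* Taking the limit and continuing analytically gives, for all nonreal $\zeta$,
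$$(Z(\zeta)-w)\int\frac{x-\chi(w)}{x-\zeta}\,\frac{z-a}{z-w}\,d\nu=(\zeta-\chi(w))(Z(\zeta)-a)M(\zeta).$$
If $\chi(w)$ is nonreal, put $\zeta=\chi(w)$ to obtain
$$\bigl(Z(\chi(w))-w\bigr)\int\frac{z-a}{z-w}\,d\nu=0.$$
The integral is holomorphic in $w\in U$ and equals $1$ at $w=a$, so its zeros are isolated. Hence $Z(\chi(w))=w$ whenever $\chi(w)\in\mathbb C\setminus\mathbb R$.

Thus $\chi$ takes each nonreal value only once. Since $\chi$ is an open map, it is injective. By (13), $\chi(U)$ is invariant under conjugation. The map $w\mapsto\chi^{-1}\bigl(\overline{\chi(w)}\bigr)$ is then an anticonformal automorphism of $U$, and it fixes $a=\chi^{-1}(\infty)$. ∎

**Choice of $a$.** The bounded domain $U$ has nonabelian fundamental group. Its conformal automorphism group is therefore discrete, and so countable [FK, §V.4]. The anticonformal automorphisms, if there are any, form a coset of this group. The fixed set of each has area zero, being the zero set of a nonzero real analytic function.

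So we can choose $a\in U$ fixed by none of them. By Lemma 7, there is $\Delta_0>0$ with $\Delta(\Omega_m,a)\ge\Delta_0$ for all large $m$.

**Passage to the limit.** Proposition 6 gives matrices $T_m$ of size $2n+2$, with $\varepsilon$ and $\kappa$ independent of $m$. They are bounded, so a subsequence converges to a matrix $T$. The matrix $T-aI$ is nilpotent.

If $F$ is an $n\times n$ rational function with poles off $K$, then along this subsequence
$$\|F(T)\|=\lim\|F(T_m)\|\le\limsup\,\sup_{\Omega_m}\|F\|\le\sup_K\|F\|.$$
So $T$ is $n$-contractive on $K$.

Proposition 6 also gives holomorphic $F^{(m)}:\Omega_m\to M_{n+1}$ with $\|F^{(m)}\|\le1$ and
$$\|F^{(m)}(T_m)\|\ge1+\kappa\varepsilon^2/4.$$
Cauchy's estimates on $D(a,r)$ show that $F^{(m)}(T)-F^{(m)}(T_m)\to0$. Fix $m$ with $\|F^{(m)}(T)\|>1$.

Extend $F^{(m)}$ by zero outside $\overline\Omega_m$. Since $\partial\Omega_m$ misses $K$, the extension is holomorphic near $K$. By Runge's theorem it is a uniform limit, on a neighbourhood of $K$, of rational functions with poles off $K$. Hence $T$ is not $(n+1)$-contractive on $K$. ∎

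## 7. Proof of Theorem B

The hypothesis implies $g\ge3$. Fix any $a\in\Omega$, and put $s=\int|h|^2d\rho$.

If $\Delta(\Omega,a)=0$, then some $iq_\theta$ with $|\theta|=1$ is real on $\Gamma$. It has one simple pole in $\Omega$, so it reflects to a function of degree two on the double. This is excluded. Hence $\Delta=\Delta(\Omega,a)>0$, and $s>0$.

For $\sigma>0$ put $t=(1+\sigma)^{-1/2}$ and
$$T_\sigma=\varphi^{-1}\begin{pmatrix}0&0&0\\1&0&0\\0&t&0\end{pmatrix}.$$
If $F(a)=0$, then
$$\|F(T_\sigma)\|=\left\|\begin{pmatrix}F_1&0\\tF_2&tF_1\end{pmatrix}\right\|.\tag{14}$$
For $f\in\mathcal S_1$ put $d=1-|f_1|^2$. The matrix in (14) is then a contraction exactly when
$$|f_2|^2\le d(d+\sigma).\tag{15}$$

**Step 1: $T_\sigma$ is not $2$-contractive if $\sigma<s$.** Apply Lemma 4 with
$$E_j=\begin{pmatrix}0&\alpha_j\\\bar\alpha_j&0\end{pmatrix}.$$
Let $v_1,v_2$ be the standard basis of $\mathbb C^2$. Since $|\alpha_1|^2+|\alpha_2|^2=s$,
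$$\|F_1v_1\|^2=1-s\varepsilon^2+O(\varepsilon^3),\qquad F_2v_1=\varepsilon sv_2+O(\varepsilon^2).$$
The matrix in (14) sends $(v_1,\varepsilon v_2)$ to a vector of squared norm
$$1-s\varepsilon^2+t^2(1+s)^2\varepsilon^2+O(\varepsilon^3).$$
Since $t^2(1+s)>1$, this exceeds $1+\varepsilon^2$ for small $\varepsilon$. Runge's theorem gives a rational function that also violates contractivity.

**Step 2: if $f\in\mathcal S_1$ and $d>0$, then $|f_2|^2<d(d+s)$.** Let $\psi$ be the holomorphic extension of $\varphi\bar\lambda$. By Lemma 2, the functions $1,\varphi,\psi$ are orthogonal in $L^2(\rho)$, with squared norms $1,1,1+s$.

For $y=b_0+b_1\varphi$, Lemma 2(a) gives
$$\langle fy,\varphi\rangle=b_0f_1,\qquad\langle fy,\psi\rangle=b_0f_2+b_1f_1.$$
By Bessel's inequality,
$$|b_0f_1|^2+\frac{|b_0f_2+b_1f_1|^2}{1+s}\le\|fy\|^2_{L^2(\rho)}\le|b_0|^2+|b_1|^2.\tag{16}$$
This proves (15) for $\sigma=s$.

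Suppose that $|f_2|^2=d(d+s)$ with $d>0$. Then the matrix in (14), with $\sigma=s$, has norm one. So both inequalities in (16) are equalities for some $y\neq0$. It follows that $|f|=1$ almost everywhere on $\Gamma$ and
$$fy=\beta_0\varphi+\beta_1\psi$$
for some constants $\beta_0,\beta_1$. Here $\beta_1\ne0$, since otherwise equality in (16) would force $|f_1|=1$.

The bounded function $f$ is thus meromorphic near $\overline\Omega$, and hence holomorphic on $\overline\Omega$. It is nonconstant and unimodular on $\Gamma$. Its argument increases along each boundary curve, so it has at least $g+1$ zeros in $\Omega$.

Put $\mu=\bar\beta_0+\bar\beta_1\lambda$. On $\Gamma$ we have $fy=\varphi\bar\mu$. Conjugating gives
$$f\mu=\bar b_0\varphi+\bar b_1,$$
first on $\Gamma$ and then identically. The right side has $g+1$ zeros in $\Omega$ if $|b_1|<|b_0|$, and none otherwise.

The function $\mu$ has exactly one pole, which is simple. Counting zeros therefore shows that $|b_1|<|b_0|$ and that $\mu$ has at most one zero in $\Omega$.

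So $y/\mu$ has exactly one zero and at most one pole in $\Omega$, and it is unimodular on $\Gamma$. It reflects to a nonconstant function of degree at most two on the double. This contradicts the hypothesis.

**Step 3: $T_\sigma$ is $1$-contractive for some $\sigma<s$.** We show that
$$\sup\left\{\frac{|f_2|^2}{d}-d:\ f\in\mathcal S_1,\ d>0\right\}<s.\tag{17}$$
Rotate $f$ so that $f_1\ge0$. In Lemma 3, $D=1-f_1$ satisfies $2D=d+O(d^2)$. Also
$$\max_{|\theta|=1}\int(\operatorname{Re}\theta h)^2d\rho=s-\Delta.$$
Since $H$ is real valued, (4), (5) and the Cauchy–Schwarz inequality give
$$|f_2|^2\le(s-\Delta)d+O(d^{3/2}).$$

So there is $d_0>0$ such that the expression in (17) is at most $s-\Delta/2$ for $0<d\le d_0$. The functions with $d\ge d_0$ form a compact set by Montel's theorem. On that set the expression is continuous and, by Step 2, less than $s$. This proves (17).

Choose $\sigma\in(0,s)$ above the supremum in (17). Then (15) holds for every $f\in\mathcal S_1$; when $d=0$, it holds because $f_2=0$ by (6). By the Möbius reduction in Proposition 6, $T_\sigma$ is $1$-contractive on $\overline\Omega$. By Step 1, it is not $2$-contractive. ∎
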